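\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\mS}{\mathcal{S}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\btheta}{\boldsymbol{\theta}}
\newcommand{\blambda}{\boldsymbol{\lambda}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}

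\title{The asymptotics of weighted orthant walks with an arbitrary stepset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mishna and Simon found the asymptotic number of centrally weighted walks in $\N^d$ when the steps lie in $\{0,\pm1\}^d$ and are symmetric across every axis. We remove all of these hypotheses. For every finite stepset in $\mathbb{Z}^d$ and all positive weights, we determine the leading asymptotics of the walks that start at the origin, stay in the orthant, and end either anywhere or on a prescribed face. The exponential growth is a constrained minimum of the inventory. The critical exponent is obtained from two cones attached to that minimum, and the leading factor is periodic and is expressed through discrete harmonic functions. The result covers all rational polyhedral cones, and gives explicit exponents for centrally weighted walks in every Weyl chamber. It extends to all starting points that satisfy a reachability condition, and an example with a stretched exponential shows that it fails for some others.
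\end{abstract}

\section{Introduction}
The number of lattice walks of length $n$ confined to a cone is expected to grow like $\gamma\rho^nn^{-\kappa}$. The exponent $\kappa$ jumps as the weights on the steps vary, and its arithmetic nature constrains the generating function. Mishna and Simon~\cite{MiSi} computed $\rho$ and $\kappa$ in every dimension for centrally weighted orthant walks with small, reflectable steps. Our main result, Theorem~\ref{thm:main}, computes them for every finite stepset and every weighting. It assumes nothing about symmetry, step length, drift, aperiodicity, or the dimension spanned by the steps.

\subsection{Walks in an orthant}
Fix a finite stepset $\mS\subset\mathbb{Z}^d$ and a subset $E$ of $[d]=\{1,\dots,d\}$. A walk with steps in $\mS$ is \emph{admissible} if it stays in $\N^d=\mathbb{Z}_{\ge0}^d$ and its endpoint $\by$ has $y_i=0$ for all $i\in E$. The choice $E=\emptyset$ gives the walks ending anywhere, and $E=[d]$ gives the excursions.

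One approach to these walks starts from the reflection principle of Gessel and Zeilberger~\cite{GeZe} or from the kernel method, and applies analytic combinatorics in several variables. It has been carried out for stepsets symmetric across all axes~\cite{MeMi,MiSi} or all but one~\cite{MeWi,KrMe}. It has also been carried out for central weightings of the Gouyou-Beauchamps model~\cite{CMMR} and of the two reflectable models of type $A_2$~\cite{GrSi}. Dimension one was settled by Banderier and Flajolet~\cite{BaFl}.

The probabilistic approach needs no symmetry, but has been restricted to particular drifts. Denisov and Wachtel~\cite{DW15,DW19} treated excursions, and walks of zero drift ending anywhere. Duraj~\cite{Du} treated the drifts for which a typical confined walk ends near the apex of the cone. Recently Nguyen and Wachtel~\cite{NgWa} treated quadrant walks whose drift points along an axis, including those that end on that axis. For a general drift, Garbit and Raschel~\cite{GaRa16} found the exponential growth. Precise asymptotics for a general drift are known for Brownian motion in Weyl chambers of type $A$~\cite{PuRo} and in a large class of other cones~\cite{GaRa14}. The corresponding question for walks is recorded as open in~\cite{CMMR}.

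\subsection{Weighted walks}
Each step $\bs$ carries a weight $w_\bs>0$, and the weight of a walk is the product of the weights of its steps. Let $q(\bx;n)$ be the total weight of the admissible walks of length $n$ that start at $\bx$, and put $q(n)=q(\mathbf 0;n)$. The central weightings of~\cite{MiSi} are $w_\bs=\prod_i\alpha_i^{s_i}$. More generally, let $Q(\bz;t)$ count weighted orthant walks from the origin by endpoint and length. Every evaluation $Q(\balpha;t)$ with $\balpha\in[0,\infty)^d$ has the form $\sum q(n)t^n$: take $E=\{i:\alpha_i=0\}$ and absorb the other $\alpha_i$ into the weights.

Call a model \emph{reduced} if every step is used by some admissible walk from the origin, and every coordinate is changed by some step. This is only a normalization. Deleting the unused steps, and then the unchanged coordinates, produces a reduced model with the same $q(n)$. If no step is left, then $q(n)=0$ for all $n\ge1$.

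\subsection{Main result and organization of the paper}
Vectors are in boldface, inequalities between vectors are componentwise, and $\by_I=(y_i)_{i\in I}$. Define
\[
L(\btheta)=\sum_{\bs\in\mS}w_\bs e^{\btheta\cdot\bs},\qquad
\Theta=\{\btheta\in\R^d:\theta_i\ge0\text{ for all }i\notin E\},\qquad
\rho=\min_{\Theta}L .
\]
For a reduced model the minimum is attained (Lemma~\ref{lem:critical}). The minimizer is unique if $\mS$ spans $\R^d$. In general, we fix a minimizer $\btheta$ with as many positive coordinates outside $E$ as possible. Let $\bX$ be the random step with $\Pb(\bX=\bs)=w_\bs e^{\btheta\cdot\bs}/\rho$, let $\bmu$ be its mean, and set
\[
Z=\{i:\mu_i=0\},\qquad B=E\cup\{i:\theta_i>0\}.
\]
We shall see that $\bmu\ge\mathbf 0$ and $B\subseteq Z$.

For $I\subseteq Z$, let $W_I$ be the span of the vectors $\bs_I$, $\bs\in\mS$. Give it the Euclidean structure in which $\bX_I$ has identity covariance. The set
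\[
K_I=\{\bz\in W_I:z_i>0\text{ for all }i\in I\}
\]
is a nonempty open convex cone. Up to scaling, it carries a unique positive harmonic function $u_I$ that vanishes on its boundary. This function is homogeneous, and we write $p_I$ for its degree. In dimension one $p_I=1$, and for a planar wedge of angle $a$ we have $p_I=\pi/a$. In any dimension $r\ge2$, the number $p_I(p_I+r-2)$ is the first Dirichlet eigenvalue of the spherical section of $K_I$. We put $p_\emptyset=0$.

\begin{thm}\label{thm:main}
Let $\mS\subset\mathbb{Z}^d$ be a nonempty finite stepset with positive weights, let $E\subseteq[d]$, and normalize the model to be reduced. Let $g$ be the greatest common divisor of the lengths of the admissible walks from the origin, so that $g=1$ if $E=\emptyset$. As $n$ tends to infinity through the multiples of $g$,
\[
q(n)\sim\gamma_n\cdot\rho^n\cdot n^{-\kappa},\qquad
\kappa=\frac{p_Z+p_B+m}{2},\qquad m=\dim W_B,
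\]
where $\gamma_n$ is positive and periodic in $n$. It is constant if $B=\emptyset$.
\end{thm}

The three terms of $\kappa$ have separate sources. The coordinates in $Z$ have no drift under the law of $\bX$, and keeping them nonnegative costs $n^{-p_Z/2}$. The coordinates in $B$ must also finish near zero. Bringing them there costs $n^{-m/2}$, and keeping them nonnegative during the approach costs $n^{-p_B/2}$.

Section~\ref{sec:proof} proves the theorem, together with a formula for $\gamma_n$ and an extension to other starting points (Theorem~\ref{thm:start}). It ends with the application to Weyl chambers. Section~\ref{sec:general} treats other cones and shows that the starting point cannot be arbitrary.

\begin{example}[An irrational exponent]
Take $E=\emptyset$, the eleven steps
\[
\pm(1,1,0),\quad(\pm1,0,0),\quad(0,\pm1,0),\quad(\pm1,0,1),\quad(0,\pm1,1),\quad(0,0,-1),
\]
and the weights $w_\bs=2^{1-s_1}$. At $\btheta=(\log2,0,0)$ the step $\bX$ is uniform and $\bmu=(0,0,3/11)$. By convexity this is the minimizer, so $\rho=22$, $B=\{1\}$ and $Z=\{1,2\}$. The correlation of $X_1$ and $X_2$ is $1/3$, so $K_Z$ is a wedge of angle $\arccos(-1/3)$. Theorem~\ref{thm:start} shows that $\gamma_n$ is constant here, and therefore
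\[
q(n)\sim\gamma\,22^n n^{-\kappa},\qquad\kappa=1+\frac{\pi}{2\arccos(-1/3)}=1.822\ldots
\]
Since $\kappa$ is irrational, $\sum q(n)t^n$ is not D-finite~\cite[Theorem 3]{BRS}.
\end{example}

\subsection{Comparison to earlier formulas}
In the setting of Mishna and Simon, $e^{\theta_i}=\max(1,1/\alpha_i)$. Hence $Z=\{i:\alpha_i\le1\}$ and $B=\{i:\alpha_i<1\}$. The coordinates in $Z$ are uncorrelated, so $u_I$ is a multiple of $\prod_{i\in I}z_i$ and $p_I=|I|$. Thus $\kappa=|Z|/2+|B|$, which is their exponent.

For stepsets spanning $\R^2$ there are six cases. Let $c$ be the correlation of $X_1$ and $X_2$, and put $p=\pi/\arccos(-c)$. With the names used in~\cite{CMMR}, the cases are:
\begin{center}
\begin{tabular}{lcccccc}
Class&free&axial&directed&balanced&transitional&reluctant\\\hline
$(|Z|,|B|)$&$(0,0)$&$(1,0)$&$(1,1)$&$(2,0)$&$(2,1)$&$(2,2)$\\
$\kappa$&$0$&$1/2$&$3/2$&$p/2$&$p/2+1$&$p+1$
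\end{tabular}
\end{center}
These are the exponents of planar Brownian motion with drift~\cite{GaRa14}. They were predicted for walks by Garbit, Mustapha and Raschel, as reported in~\cite{CMMR}.

In dimension $d$, the case $Z=\emptyset$ follows from the law of large numbers. The case $(Z,B)=([d],\emptyset)$ is that of~\cite{DW15}, and the case $B=[d]$ is that of~\cite{DW15,Du}. The paper~\cite{NgWa} concerns $d=2$ and $|Z|=1$. As far as we know, for $d\ge2$ the remaining cases, which include the transitional class in the quadrant, were previously proved only for special families of stepsets.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We rely on the integral limit theorem of Denisov and Wachtel, and on their method of combining it with time reversal and the classical local limit theorem. The new point is to use it in two different cones, one for each end of the walk, and to join the two estimates. Exponents of tangent cones also appear in the boundary estimates for driftless walks of~\cite{RaTa,DRTW}, which we do not use. The proof has five steps:
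\begin{enumerate}\setlength\itemsep{-.25em}
\item Locate the critical point, and write $q(\bx;n)$ as an expectation;
\item Estimate the beginning of the walk, using $K_Z$;
\item Estimate the end of the walk, read backwards, using $K_B$;
\item Compare the harmonic functions of the two cones;
\item Join the two parts of the walk.
\end{enumerate}
The letters $c$ and $C$ denote positive constants that may change from line to line. On $W_I$, lengths and volumes refer to the Euclidean structure defined above. On $\R^I$, the symbol $|\cdot|$ is any fixed norm. An integral over a space of dimension zero is an evaluation.

\subsection{The critical point}
Call $\bx\in\N^d$ \emph{unobstructed} if, for every $R$, some admissible walk from $\bx$ uses each step at least $R$ times and visits a point whose coordinates are all at least $R$. This is a relative of the reachability conditions in~\cite{DW15,BBM}. The next lemma uses the familiar monotonicity of orthant walks.

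\begin{lemma}\label{lem:origin}
In a reduced model, the origin is unobstructed.
\end{lemma}
\begin{proof}
Let $\omega$ and $\omega'$ be admissible walks from the origin, and insert the steps of $\omega'$ at any position in $\omega$. The inserted part is translated by a point of $\N^d$, and the rest of $\omega$ is translated by the endpoint of $\omega'$. So the new walk is admissible. If $\omega$ visits $\bz$ and $\omega'$ visits $\bz'$, insertion at $\bz$ gives a walk that visits $\bz+\bz'$. Every step occurs in some admissible walk, and hence every coordinate is positive somewhere along some admissible walk. Repeated insertion proves the lemma.
\end{proof}

From now on we assume only that $\bx$ is an unobstructed point of a model, reduced or not. The span $W$ of $\mS$ then contains a vector with positive coordinates. In particular, the cones $K_I$ are nonempty.

\begin{lemma}\label{lem:critical}
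The function $L$ attains its minimum on $\Theta$. We have $\bmu\ge\mathbf 0$ and $B\subseteq Z$. Moreover, some $\bh\in W$ satisfies $\bh_B=\mathbf 0$ and $h_i>0$ for all $i\in Z\setminus B$.
\end{lemma}
\begin{proof}
Suppose that $\bc\in\Theta$ and $\bc\cdot\bs\le0$ for all $\bs\in\mS$. The endpoint $\by$ of an admissible walk satisfies $\bc\cdot\by\ge0$. Taking a walk from $\bx$ that uses each step at least $R$ times, we get $R\,|\bc\cdot\bs|\le\bc\cdot\bx$ for all $R$ and $\bs$. Hence $\bc\perp W$. Now $L$ depends only on the orthogonal projection of its argument onto $W$, and the projection of $\Theta$ is a closed polyhedral cone. We have just shown that each nonzero vector of this cone has positive inner product with some step. So $L$ tends to infinity on this cone, and has a minimum there.

Since $L$ is strictly convex on $W$, the law of $\bX$ does not depend on the minimizer. Averaging two minimizers shows that $B$ is well defined too. As $\nabla L(\btheta)=\rho\bmu$, minimality gives $\mu_i\ge0$ for all $i$, and $\mu_i=0$ for $i\in B$.

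Suppose that no $\bh$ exists. By the separation theorem, there is a nonzero $\bc\ge\mathbf 0$, supported on $Z\setminus B$, that is orthogonal to $\{\by\in W:\by_B=\mathbf 0\}$. Then $\bc-\bc'\perp W$ for some $\bc'$ supported on $B$. For small $\epsilon>0$, the point $\btheta+\epsilon(\bc-\bc')$ is a minimizer in $\Theta$ with more positive coordinates outside $E$ than $\btheta$. This is a contradiction.
\end{proof}

\subsection{A probabilistic expression}
Let $\bxi(n)$ be the sum of $n$ independent copies of $\bX$. Let $\tau^I_\bx$ be the first time at which $\bx_I+\bxi_I(n)$ leaves $\N^I$, and put $\tau_\bx=\tau_\bx^{[d]}$. Since $\btheta$ vanishes outside $B$, the usual Cram\'er change of weights gives
\begin{equation}\label{eq:tilt}
q(\bx;n)=\rho^ne^{\btheta\cdot\bx}\,G_n,\qquad G_n=\Ex\bigl[\phi(\bx_B+\bxi_B(n));\ \tau_\bx>n\bigr].
\end{equation}
Here, for $\by\in\N^B$, we set $\phi(\by)=e^{-\btheta_B\cdot\by}$ if $\by_E=\mathbf 0$, and $\phi(\by)=0$ otherwise. By the definition of $B$,
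\begin{equation}\label{eq:phi}
\phi(\by)\le e^{-c|\by|}\qquad(\by\in\N^B).
\end{equation}
Extend $u_I$ by zero outside $K_I$. Normalize it, and define $\psi_I$, by
\[
\int_{K_I}u_I(\bz)^2e^{-|\bz|^2/2}\,d\bz=1,\qquad\psi_I(\bz)=u_I(\bz)e^{-|\bz|^2/2}.
\]

The next result is contained in~\cite[Theorems 1 and 3, Lemma 13]{DW15}. The extendability assumption on $u$ made there is not needed for bounded steps~\cite[Remark 4]{DW15}, and is removed for all convex cones in~\cite{DW19}.

\begin{thm}[Denisov and Wachtel]\label{thm:DW}
Let $K$ be a proper open convex cone in a Euclidean space. Let $u$ be its positive harmonic function vanishing on the boundary, homogeneous of degree $p$. Let $\bzeta(n)$ be a random walk whose increments are bounded, centred and of identity covariance. Let $T_\by$ be the exit time of $\by+\bzeta(n)$ from $K$. There are a constant $c_0>0$ and a function $U\ge0$, zero outside $K$, with the following properties.
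\begin{enumerate}\setlength\itemsep{-.25em}
\item For $\by\in K$ we have $U(\by)=\Ex\,U(\by+\bzeta(1))$ and $U(\by)\le C(1+|\by|)^p$.
\item As $t\to\infty$, $t^{-p}U(t\bz)\to u(\bz)$ locally uniformly in $K$.
\item For $\by\in K$, the measures $n^{p/2}\,\Pb(\bzeta(n)/\sqrt n\in d\bz,\ T_\by>n)$ converge weakly to the measure $c_0U(\by)\,u(\bz)e^{-|\bz|^2/2}d\bz$ on $K$.
\end{enumerate}
\end{thm}

We also use a standard consequence of weak convergence.
\begin{quote}
$(\ast)$ Let finite measures $\mathfrak m_n$ converge weakly to a measure $\mathfrak m$ carried by an open set $O$. Suppose that $f_n(\bz_n)\to f(\bz)$ whenever points $\bz_n$ in the support of $\mathfrak m_n$ tend to $\bz\in O$. Then $\int f_n\,d\mathfrak m_n\to\int f\,d\mathfrak m$ if the $f_n$ are uniformly bounded. The same holds if the $f_n$ are bounded by a fixed polynomial and the $\mathfrak m_n$ have uniformly Gaussian tails.
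\end{quote}
Such tail bounds come from the following lemma.

\begin{lemma}\label{lem:tails}
Let $\zeta(n)$ be a centred coordinate of a random walk with bounded increments. Let $\tau$ be a stopping time of the whole walk such that $\Pb(\tau>n)\le A(1+n)^{-p/2}$ for all $n\ge0$. Then, for $k\ge1$ and $t\ge1$,
\[
\Pb\Bigl(\tau>k,\ \max_{i\le k}|\zeta(i)|>t\sqrt k\Bigr)\le CA\,k^{-p/2}e^{-ct^2},
\]
where $c$ and $C$ depend only on the walk and on $p$.
\end{lemma}
\begin{proof}
Put $k_j=\lfloor2^{-j}k\rfloor$. If the maximum exceeds $t\sqrt k$, then for some $j\ge0$
\[
\max_{k_{j+1}\le i\le k_j}|\zeta(i)-\zeta(k_{j+1})|>(1-2^{-1/4})\,2^{-j/4}\,t\sqrt k .
\]
This event is independent of $\{\tau>k_{j+1}\}$. By Hoeffding's maximal inequality~\cite{Ho}, it has probability at most $2\exp(-ct^22^{j/2})$. Since $1+k_{j+1}\ge2^{-j-1}k$, the probability in the lemma is at most
\[
CAk^{-p/2}\sum_{j\ge0}2^{jp/2}\exp(-ct^22^{j/2}).\qedhere
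\]
\end{proof}

\subsection{The beginning of the walk}
We adapt Theorem~\ref{thm:DW} in two ways. Coordinates with positive drift are allowed; we handle them as in the planar case~\cite{NgWa}. Also, the walk lives in $(\bx+W)\cap\N^d$, which need not be the set of lattice points of a translated cone.

\begin{proposition}\label{prop:begin}
Put $p=p_Z$. The following hold for every $\bx\in\N^d$, unobstructed or not.
\begin{enumerate}\setlength\itemsep{-.25em}
\item[(a)] $\Pb(\tau_\bx>n)\le\Pb(\tau^Z_\bx>n)\le C(1+|\bx_Z|)^p(1+n)^{-p/2}$, with $C$ independent of $\bx$ and $n$.
\item[(b)] The limit $V(\bx)=\lim_n\Ex[u_Z(\bxi_Z(n));\tau_\bx>n]$ exists and is finite. The measures
\[
n^{p/2}\,\Pb\bigl(\bxi_Z(n)/\sqrt n\in d\bz,\ \tau_\bx>n\bigr)
\]
converge weakly to $V(\bx)\psi_Z(\bz)\,d\bz$.
\item[(c)] $V(\bx)=\Ex[V(\bx+\bX);\tau_\bx>1]$. Moreover, $V(\bx)>0$ once all coordinates of $\bx$ are large enough.
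\end{enumerate}
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:DW} to $\bxi_Z$ and $K_Z$. (If $Z=\emptyset$, take $U=c_0=1$ and $T_\by=\infty$.) Fix $\by_0\in K_Z$ with $U(\by_0)>0$. Choose $\by^+\in K_Z$ with all coordinates strictly larger than those of $\bx_Z$, and with $|\by^+|\le C(1+|\bx_Z|)$. Then $\tau_\bx^Z\le T_{\by^+}$.

(a) By Theorem~\ref{thm:DW} there is a $t_0$ such that, for all integers $t\ge t_0$,
\[
\Pb\bigl(T_{\by_0}>t,\ \xi_i(t)\ge\sqrt t\text{ for all }i\in Z\bigr)\ge ct^{-p/2}.
\]
Given $\by\in K_Z$, take $t=t_0+\lceil\max_iy_i^2\rceil$. The survival probability increases with each coordinate of the starting point, so
\[
C(1+n)^{-p/2}\ge\Pb(T_{\by_0}>t+n)\ge ct^{-p/2}\,\Pb(T_\by>n).
\]
Thus $\Pb(T_\by>n)\le C(1+|\by|)^p(1+n)^{-p/2}$. Taking $\by=\by^+$ gives (a).

(b) Let $\sigma=\tau_\bx^{[d]\setminus Z}$. The coordinates outside $Z$ have positive drift, so $\Pb(\sigma=i)\le Ce^{-ci}$ uniformly in $\bx$. We use the Markov property at time $i$, part (a), and the inequality $n\le(1+i)(1+n-i)$. They give
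\begin{equation}\label{eq:drift}
\Pb(l<\sigma\le n,\ \tau^Z_\bx>n)\le C\sum_{l<i\le n}e^{-ci}\frac{(1+|\bx_Z|+i)^p}{(1+n-i)^{p/2}}
\le C(1+|\bx_Z|)^pe^{-cl}n^{-p/2}.
\end{equation}
Fix $\bx$ and a continuous function $f:W_Z\to[0,1]$. Put
\begin{align*}
a_n&=n^{p/2}\,\Ex[f(\bxi_Z(n)/\sqrt n);\tau_\bx>n],& \nu&=c_0\textstyle\int f\psi_Z,\\
A_l^+&=\Ex[U(\by^++\bxi_Z(l));\tau_\bx>l],& A_l^-&=\Ex[U(\bxi_Z(l));\tau_\bx>l].
\end{align*}
Let $l\le n$. If $\tau_\bx>n$, then $\tau_\bx>l$ and $\by^++\bxi_Z(i)\in K_Z$ for $l\le i\le n$. Conversely, suppose that $\tau_\bx>l$ and $\bxi_Z(i)\in K_Z$ for $l\le i\le n$. Then either $\tau_\bx>n$ or the event in~\eqref{eq:drift} occurs. For fixed $l$, the vector $\bxi(l)$ takes finitely many values. Conditioning on the first $l$ steps and applying Theorem~\ref{thm:DW}, we obtain
\begin{equation}\label{eq:sandwich}
\nu A_l^--Ce^{-cl}\le\liminf_n a_n\le\limsup_n a_n\le\nu A_l^+ .
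\end{equation}
Since $U$ is harmonic, $A_l^+$ decreases to a limit $A$. Furthermore $|A_l^+-A_l^-|\le\int f_l\,d\mathfrak m_l$, where
\[
f_l(\bz)=l^{-p/2}\bigl|U(\by^++\sqrt l\,\bz)-U(\sqrt l\,\bz)\bigr|,\qquad
\mathfrak m_l(d\bz)=l^{p/2}\,\Pb\bigl(\bxi_Z(l)/\sqrt l\in d\bz,\ T_{\by^+}>l\bigr).
\]
The $f_l$ are bounded by a fixed polynomial, and tend to zero locally uniformly in $K_Z$. The $\mathfrak m_l$ have uniformly Gaussian tails by Lemma~\ref{lem:tails}. So $(\ast)$ gives $A_l^-\to A$, and~\eqref{eq:sandwich} proves the weak convergence with $V(\bx)=c_0A$.

Finally, apply $(\ast)$ to the function $u_Z$, with tails again controlled by Lemma~\ref{lem:tails}. As $u_Z$ is homogeneous and $\int u_Z\psi_Z=1$, this gives the stated formula for $V$.

(c) By (b), $n^{p/2}\,\Pb(\tau_\bx>n)\to V(\bx)\int\psi_Z$. Conditioning on the first step gives the identity in (c). The same limit shows that $V$ increases with each coordinate, so it suffices to find one point where $V>0$. Fix $\bx_Z\ge\by_0$, and let the other coordinates of $\bx$ equal $R$. Then $\sigma>cR$. By~\eqref{eq:drift}, for large $n$,
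\[
\Pb(\tau_\bx>n)\ge\Pb(T_{\by_0}>n)-Ce^{-cR}n^{-p/2}\ge(c-Ce^{-cR})\,n^{-p/2}.
\]
Hence $V(\bx)>0$ for large $R$.
\end{proof}

The proof used only that the drift is nonnegative and that the steps span a space containing a positive vector. It therefore applies to the centred walk $-\bxi_B$ in $\N^B$, whose cone is $K_B$. For $\by\in\N^B$, write $\tau'_\by$ for the exit time of $\by-\bxi_B(n)$ from $\N^B$, and $V'(\by)$ for the resulting harmonic function.

\subsection{The end of the walk}
Fix a step $\bs^0$. For $I\subseteq Z$, the differences $\bs_I-\bs^0_I$ generate a lattice of full rank in $W_I$, because $\bX_I$ is centred. Let $\Lambda$ be this lattice for $I=B$, and let $\Delta$ be its covolume in $W_B$. The classical local limit theorem~\cite[Theorem 22.1]{BR} states that
\begin{equation}\label{eq:llt}
\sup_{\bz\in n\bs_B^0+\Lambda}\Bigl|n^{m/2}\,\Pb(\bxi_B(n)=\bz)-\Delta\,(2\pi)^{-m/2}e^{-|\bz|^2/2n}\Bigr|\longrightarrow0 .
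\end{equation}
The same theorem gives, for every $I\subseteq Z$,
\begin{equation}\label{eq:conc}
\sup_\bz\Pb(\bxi_I(n)=\bz)\le Cn^{-(\dim W_I)/2}.
\end{equation}

The next lemma is a version of the local theorem of~\cite{DW15} that allows periodic walks. We follow their argument.

\begin{lemma}\label{lem:local}
For $\by,\bz\in\N^B$ and $k\ge1$, put
\[
\Pi_k(\by,\bz)=k^{(m+p_B)/2}\,\Pb(\by-\bxi_B(k)=\bz,\ \tau'_\by>k).
\]
Then $\Pi_k(\by,\bz)\le C(1+|\by|)^{p_B}$. If $\by$ is fixed, $k\to\infty$, and $\bz\in\by-k\bs_B^0+\Lambda$ varies so that $\bz/\sqrt k\to\bv\in K_B$, then $\Pi_k(\by,\bz)\to\Delta V'(\by)\psi_B(\bv)$.
\end{lemma}
\begin{proof}
The first $\lfloor k/2\rfloor$ steps must survive and, given these, the other steps have a prescribed sum. Proposition~\ref{prop:begin}(a) and~\eqref{eq:conc} give the bound.

For the limit, fix $0<\eta<1/3$ and put $l=\lfloor\eta k\rfloor$. Replace the condition $\tau'_\by>k$ by $\tau'_\by>k-l$. Apply~\eqref{eq:llt} to the last $l$ steps, and Proposition~\ref{prop:begin}(b) to the others. The modified quantity converges to
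\[
\Delta V'(\by)(1-\eta)^{-p_B/2}\int_{W_B}(2\pi\eta)^{-m/2}
\exp\Bigl(-\frac{|\bv-\sqrt{1-\eta}\,\bv'|^2}{2\eta}\Bigr)\psi_B(\bv')\,d\bv'.
\]
As $\eta\to0$ this tends to $\Delta V'(\by)\psi_B(\bv)$, because $\psi_B$ is bounded and continuous.

It remains to bound the paths added by the modification. For large $k$, all coordinates of $\bz$ exceed $\delta\sqrt k$, where $\delta>0$ depends only on $\bv$. An added path survives its first $\lfloor k/3\rfloor$ steps, and one of its coordinates moves by more than $\delta\sqrt k$ within its last $l$ steps. Given these two blocks, the middle block has a prescribed sum. By Proposition~\ref{prop:begin}(a), Hoeffding's inequality and~\eqref{eq:conc}, the added paths have probability at most
\[
C(1+|\by|)^{p_B}k^{-p_B/2}\cdot e^{-c\delta^2/\eta}\cdot k^{-m/2}.
\]
Letting $k\to\infty$ and then $\eta\to0$ completes the proof.
\end{proof}

The point $\bx_B+\bxi_B(n)$ lies in the coset $\Lambda_n=\bx_B+n\bs_B^0+\Lambda$. Since $\Lambda$ has finite index in $W_B\cap\mathbb{Z}^B$, the vector $\bs^0_B$ has a finite order $P$ modulo $\Lambda$. So
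\begin{equation}\label{eq:bn}
b_n=\sum_{\by\in\Lambda_n\cap\N^B}\phi(\by)V'(\by)
\end{equation}
depends only on $n$ modulo $P$. The sum converges by~\eqref{eq:phi}, since $V'$ grows at most polynomially.

For $\bz\in\N^B$, let $\mathcal E_k(\bz)$ be the expectation of $\phi(\bz+\bxi_B(k))$ on the event that $\bz+\bxi_B$ stays in $\N^B$ up to time $k$. Reversing the order of the steps gives
\[
k^{(m+p_B)/2}\mathcal E_k(\bz)=\sum_{\by\in\N^B}\phi(\by)\,\Pi_k(\by,\bz).
\]
By Lemma~\ref{lem:local} and~\eqref{eq:phi}, this is uniformly bounded. If $\bz\in\Lambda_{n-k}$, only the points $\by\in\Lambda_n$ contribute. Dominated convergence therefore gives
\begin{equation}\label{eq:end}
k^{(m+p_B)/2}\mathcal E_k(\bz)\longrightarrow\Delta\,b_n\,\psi_B(\bv)
\end{equation}
when $k\to\infty$, $n$ stays in one class modulo $P$, $\bz\in\Lambda_{n-k}$ and $\bz/\sqrt k\to\bv\in K_B$.

\subsection{Comparing the two cones}
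Let $H=\{\bz\in W_Z:\bz_B=\mathbf 0\}$. The projection $W_Z\to W_B$ sends $\bX_Z$ to $\bX_B$, and both have identity covariance. Hence it restricts to an isometry from $H^\perp$ onto $W_B$. We may thus write $W_Z=H\oplus W_B$ orthogonally, with $\bz=(\bh,\bz_B)$. The set
\[
F=\{\bh\in H:h_i>0\text{ for all }i\in Z\setminus B\}
\]
is open in $H$, and is nonempty by Lemma~\ref{lem:critical}.

We need the boundary Harnack principle~\cite{JK} in the following form. Let $D$ be a convex domain and let $O$ be a ball centred at a point of $\partial D$. Suppose that two functions are positive and harmonic in $D\cap O$, and vanish continuously on $\partial D\cap O$. Then, near the centre of $O$, their ratio extends to a positive continuous function on $\overline D$.

\begin{lemma}\label{lem:cones}
The function $\chi(\bz)=u_Z(\bz)/u_B(\bz_B)$ on $K_Z$ has a positive continuous extension to $F$. Moreover,
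\[
J(\eta):=\eta^{-m-p_B}\int_{K_Z}\psi_B(\bz_B/\eta)\,\psi_Z(\bz)\,d\bz
\ \xrightarrow[\eta\to0]{}\ \Gamma:=\int_F\chi(\bh)e^{-|\bh|^2/2}\,d\bh,
\]
and $0<\Gamma<\infty$.
\end{lemma}
\begin{proof}
If $B=\emptyset$, then $F=K_Z$ and $\chi=u_Z$, and there is nothing to prove. Otherwise let $D=H\times K_B$, a convex domain containing $K_Z$. The function $\bz\mapsto u_B(\bz_B)$ is positive and harmonic on $D$, and vanishes on $\partial D$. Near a point of $F$, the domains $D$ and $K_Z$ coincide. The boundary Harnack principle gives the extension.

Next we bound $\chi$. The function $u_Z$, extended by zero, is continuous and subharmonic, and it vanishes on $\partial D$. Let $u^*$ be the harmonic function in $D\cap\{|\bz|<1\}$ with boundary values $u_Z$. Then $u_Z\le u^*$ by the maximum principle. Near the origin, $u^*(\bz)\le Cu_B(\bz_B)$ by the boundary Harnack principle. So $\chi$ is bounded near the origin. As $\chi$ is positive and homogeneous, it follows that $p_Z\ge p_B$ and $\chi(\bz)\le C|\bz|^{p_Z-p_B}$ throughout $K_Z$.

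Put $\chi=0$ on $D\setminus K_Z$ and substitute $\bz=(\bh,\eta\bv)$. This gives
\[
J(\eta)=\int_H\int_{K_B}\chi(\bh,\eta\bv)\,u_B(\bv)^2\,e^{-|\bh|^2/2-(1+\eta^2)|\bv|^2/2}\,d\bv\,d\bh .
\]
As $\eta\to0$, the factor $\chi(\bh,\eta\bv)$ tends to $\chi(\bh)$ if $\bh\in F$, and to $0$ if $\bh\notin\overline F$. Dominated convergence and the normalization of $u_B$ finish the proof.
\end{proof}

\subsection{Subexponential growth and the constant}
\begin{thm}\label{thm:start}
Let $\bx$ be an unobstructed starting point for a finite weighted stepset and a set $E\subseteq[d]$. Then
\[
q(\bx;n)=\bigl(\gamma_n(\bx)+o(1)\bigr)\,\rho^nn^{-\kappa},\qquad
\gamma_n(\bx)=\Gamma\cdot\Delta\cdot e^{\btheta\cdot\bx}V(\bx)\cdot b_n .
\]
The sequence $\gamma_n(\bx)$ depends only on $n$ modulo $P$, and is not identically zero. If $E=\emptyset$, all its terms are positive.
\end{thm}
\begin{proof}
Fix $0<\epsilon<1/3$, put $k=\lfloor\epsilon n\rfloor$, and let $n\to\infty$ in one class modulo $P$. During the last $k$ steps, we drop the constraints on the coordinates outside $B$. This replaces the quantity $G_n$ of~\eqref{eq:tilt} by the larger quantity
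\[
G_{n,k}=\Ex\bigl[\mathcal E_k(\bx_B+\bxi_B(n-k));\ \tau_\bx>n-k\bigr].
\]

\emph{The main term.} Put $\eta=\sqrt{\epsilon/(1-\epsilon)}$. If $\bxi_Z(n-k)/\sqrt{n-k}$ tends to $\bz\in K_Z$, then $(\bx_B+\bxi_B(n-k))/\sqrt k$ tends to $\bz_B/\eta\in K_B$. So Proposition~\ref{prop:begin}(b), the limit~\eqref{eq:end} and $(\ast)$ give
\begin{equation}\label{eq:main}
\lim_n n^\kappa G_{n,k}=\Delta\,b_nV(\bx)\,(1-\epsilon)^{-\kappa}J(\eta).
\end{equation}

\emph{The error term.} The difference $G_{n,k}-G_n$ comes from the paths with $\tau_\bx>n-k$ and $\tau^B_\bx>n$ in which some coordinate $j\notin B$ is negative at a time in $(n-k,n]$. If $j\notin Z$, this coordinate has positive drift, and these paths contribute $O(e^{-cn})$.

Now let $j\in Z\setminus B$, and put $\delta=\epsilon^{1/4}$. Coordinate $j$ takes both a nonnegative and a negative value during $[n-k,n]$. So at least one of the following holds:
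\[
\text{(i)}\ \ |x_j+\xi_j(n)|\le\delta\sqrt n,\qquad\qquad
\text{(ii)}\ \ \max_{i\le k}|\xi_j(n)-\xi_j(n-i)|>\delta\sqrt n .
\]
Fix the value $\by\in\N^B$ of $\bx_B+\bxi_B(n)$, and put $l=\lfloor n/3\rfloor$. In both cases the first $l$ steps satisfy $\tau_\bx>l$, which has probability at most $Cn^{-p_Z/2}$.

In case (i), the last $l$ steps, read backwards from $\by$, stay in $\N^B$. This has probability at most $C(1+|\by|)^{p_B}n^{-p_B/2}$. Condition on the first $l$ and the last $l$ steps. The sum of the other steps then has prescribed coordinates in $B$, and at most $2\delta\sqrt n+1$ possible values in coordinate $j$. Lemma~\ref{lem:critical} shows that $\dim W_{B\cup\{j\}}=m+1$. By~\eqref{eq:conc}, for large $n$, case (i) has probability at most
\[
C(1+|\by|)^{p_B}\,\delta\,n^{-\kappa}.
\]

In case (ii), the last $k$ steps, read backwards from $\by$, stay in $\N^B$ and move by more than $\epsilon^{-1/4}\sqrt k$ in coordinate $j$. Apply Lemma~\ref{lem:tails} to the walk $-\bxi$ and the stopping time $\tau'_\by$. It bounds the probability of this by $C(1+|\by|)^{p_B}k^{-p_B/2}e^{-c/\sqrt\epsilon}$. Given the first $l$ and the last $k$ steps, the sum of the others has prescribed coordinates in $B$. By~\eqref{eq:conc}, for large $n$, case (ii) has probability at most
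\[
C(1+|\by|)^{p_B}\,\epsilon^{-p_B/2}e^{-c/\sqrt\epsilon}\,n^{-\kappa}.
\]

In both bounds, the constants and the threshold for $n$ do not depend on $\by$, and the constants do not depend on $\epsilon$. Multiplying by $\phi(\by)$ and summing over $\by$ and $j$, we get
\[
\limsup_n\,n^\kappa(G_{n,k}-G_n)\le C\bigl(\epsilon^{1/4}+\epsilon^{-p_B/2}e^{-c/\sqrt\epsilon}\bigr).
\]
Let $\epsilon\to0$. By~\eqref{eq:main} and Lemma~\ref{lem:cones}, $n^\kappa G_n\to\Gamma\Delta V(\bx)b_n$. With~\eqref{eq:tilt}, this is the stated formula.

\emph{Positivity.} By Proposition~\ref{prop:begin}(c), there is an $R$ such that $V$ and $V'$ are positive at all points whose coordinates are at least $R$. Call such points \emph{deep}. Take an admissible walk from $\bx$ that visits a deep point, with length $n_0$ and endpoint $\by$. Harmonicity along its first part gives $V(\bx)>0$. Harmonicity along its second part, reversed, gives $V'(\by_B)>0$. Since $\by_B\in\Lambda_{n_0}$ and $\phi(\by_B)>0$, we have $b_{n_0}>0$.

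If $E=\emptyset$, then $\phi$ is positive on $\N^B$. Every coset $\Lambda_n$ contains deep points, because $\Lambda$ has full rank in $W_B$ and $K_B\neq\emptyset$. So every $b_n$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:origin}, Theorem~\ref{thm:start} applies with $\bx=\mathbf 0$. If $B=\emptyset$, then $P=1$. It remains to show that $b_n>0$ whenever $g$ divides $n$.

The lengths of the admissible walks from the origin are closed under addition, so they include all large multiples of $g$. Given $n$ divisible by $g$, take an admissible walk whose length is congruent to $n$ modulo $P$. Append $P$ copies of an admissible walk that visits a deep point. The result is admissible, visits a deep point, and has length congruent to $n$ modulo $P$. The positivity argument above gives $b_n>0$.
\end{proof}

Mishna and Simon proposed extending their theorem to other Weyl groups. For these the exponent is explicit, even when the steps are too long for the reflection principle. Let $\Phi$ be a reduced crystallographic root system spanning $\R^d$, with simple roots $\bbeta_1,\dots,\bbeta_d$ and coroots $\bbeta_i^\vee$. For $I\subseteq[d]$, let $N_I$ be the number of positive roots in the span of the $\bbeta_i$, $i\in I$.

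\begin{corollary}[Weyl chambers]\label{cor:weyl}
Let $\mS$ be a finite subset of the weight lattice that spans $\R^d$, with positive weights $a_\bs$, and suppose that both are invariant under the Weyl group. Let $\blambda\in\R^d$ and $w_\bs=a_\bs e^{\blambda\cdot\bs}$. Write the point of the closed dominant chamber nearest to $\blambda$ as $\blambda^+=\blambda+\sum_i\theta_i\bbeta_i^\vee$, and put
\[
Z=\{i:\blambda^+\cdot\bbeta_i=0\},\qquad B=\{i:\theta_i>0\}.
\]
The total weight of the walks of length $n$ from the origin that stay in the closed dominant chamber is asymptotic to
\[
\gamma_n\cdot\Bigl(\sum_{\bs\in\mS}a_\bs e^{\blambda^+\cdot\bs}\Bigr)^{n}\cdot n^{-(N_Z+N_B+|B|)/2},
\]
with $\gamma_n$ positive and periodic.
\end{corollary}
\begin{proof}
The coordinates $\by\cdot\bbeta_i^\vee$ identify the weight lattice with $\mathbb{Z}^d$, and the chamber with the orthant. Let $I_0$ be the set of coordinates that some walk from the origin makes positive. By concatenation, we can reach points whose coordinates in $I_0$ are arbitrarily large.

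Suppose that $I_0\ne[d]$, and take a step with a nonzero coordinate outside $I_0$. Consider its orbit under the group generated by the simple reflections indexed outside $I_0$. This orbit contains a step whose coordinates outside $I_0$ are nonnegative. They are not all zero, since the group would then fix that step. Taking this step from a suitable reachable point contradicts the definition of $I_0$. So $I_0=[d]$, and the model is reduced.

The nearest point satisfies $\theta_i\ge0$ and $\theta_i\,(\blambda^+\cdot\bbeta_i)=0$ for all $i$. The function
\[
t\mapsto\sum_\bs a_\bs e^{(\blambda^++t\bbeta_i^\vee)\cdot\bs}
\]
is strictly convex, and is symmetric about $t=-\blambda^+\cdot\bbeta_i/2$. Its derivative at $0$, which is $\partial_iL(\btheta)$, therefore has the sign of $\blambda^+\cdot\bbeta_i$. By convexity $\btheta$ minimizes $L$ on $\Theta$, and $Z$ and $B$ are the sets in Theorem~\ref{thm:main}.

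For $I\subseteq Z$, the law of $\bX$ is invariant under the simple reflections indexed by $I$. They generate a group of isometries of $W_I$ with $N_I$ mirrors and with chamber $K_I$. The product of the linear forms defining the mirrors is a skew-invariant polynomial of least degree, so its Laplacian vanishes. Hence it is a multiple of $u_I$, and $p_I=N_I$. Finally $m=|B|$, because $\mS$ spans $\R^d$.
\end{proof}

\begin{example}[Type $A_2$]
The exponents in the six classes are $0$, $1/2$, $3/2$, $3/2$, $5/2$ and $4$, in the order of the table in the introduction. The value $5/2$ belongs to the two boundary regimes whose asymptotics are left conjectural in~\cite{GrSi}.
\end{example}

\section{General observations and future work}\label{sec:general}
Theorem~\ref{thm:main} applies to every rational polyhedral cone. If the cone is $\{\by:M\by\ge\mathbf 0\}$ for an integer matrix $M$, then $\by\mapsto M\by$ turns its walks into orthant walks. Steps with the same image are merged by adding their weights. The new steps need not span the ambient space, which is one reason for allowing that case throughout.

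Formula~\eqref{eq:bn} locates the periodicity of the leading factor that was observed in~\cite{CMMR,MiSi}. The coordinates in $B$ finish at bounded distance from zero, so they detect the coset $\Lambda_n$.

If $E=\emptyset$ and the model is reduced, every starting point is unobstructed, since a walk from the origin can be translated. One might hope for a formula of the same shape for every model and every starting point. This is false. The example below stores a finite control state in extra coordinates, a standard device for vector addition systems.

\begin{proposition}
There are an unweighted stepset $\mS\subset\{0,\pm1\}^6$ and a point $\bx\in\N^6$ such that, with $E=\emptyset$ and for large $n$,
\[
2^ne^{-Cn^{1/3}}\le q(\bx;n)\le2^ne^{-cn^{1/3}}.
\]
\end{proposition}
\begin{proof}
Write $[ij]=\mathbf e_j-\mathbf e_i\in\mathbb{Z}^4$. Take $\bx=(0,0,\mathbf e_1)$ and the seven steps
\[
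(1,0,[12]),\quad(0,0,[21]),\quad(0,0,[13]),\quad(\pm1,\mp1,[34]),\quad(\pm1,\mp1,[43]).
\]
The last four coordinates hold a single token. Exactly one walk of each length never uses the third step. Any other walk alternates the first two steps $N$ times, for some $N\ge0$, and then takes the third. After that, its second coordinate performs a $\pm1$ walk in $\{0,\dots,N\}$ starting at $0$. If $a_N(l)$ is the number of such $\pm1$ walks of length $l$, then
\[
q(\bx;n)=1+\sum_{0\le2N<n}a_N(n-2N-1).
\]
The path on $N+1$ vertices has spectral radius $r_N=2\cos\frac{\pi}{N+2}$, with eigenvector $\bigl(\sin\frac{\pi(i+1)}{N+2}\bigr)_{i=0}^N$. Hence
\[
\sin\tfrac{\pi}{N+2}\cdot r_N^{\,l}\le a_N(l)\le\sqrt{N+1}\cdot r_N^{\,l}.
\]
The term $N=0$ vanishes for $n\ge2$. For $N\ge1$, the quantity $\log(2/r_N)$ is of order $N^{-2}$. So, up to factors polynomial in $n$, the $N$th term lies between $2^ne^{-C(N+n/N^2)}$ and $2^ne^{-c(N+n/N^2)}$. The minimum of $N+n/N^2$ is of order $n^{1/3}$.
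\end{proof}

It remains open to classify the behaviours that can occur from obstructed starting points. Our method also gives only the leading term, whereas the analytic methods give closed-form constants and further terms for the models to which they apply. Error terms, infinite stepsets with exponential moments, and irrational polyhedral cones are natural next problems.

\end{document}
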